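\documentclass[10pt, reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\core}{core}
\DeclareMathOperator{\Tor}{Tor}
\newcommand{\barr}{\bar{\mathrm{r}}}
\newcommand{\rr}{\mathrm{r}}
\newcommand{\kk}{\Bbbk}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[A trace inequality for intersections of subgroups]
{A trace inequality for the rank of the intersection of two subgroups in a free group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To a finitely generated subgroup $H$ of a free group we attach rational numbers $\la_1(H)\ge\dots\ge\la_m(H)\ge1$ whose sum is the reduced rank of $H$. Here $m$ is the least reduced rank of a subgroup containing $H$. We prove that the generalized intersection of $H$ and $K$ has reduced rank at most $\sum_i\la_i(H)\la_i(K)$. This inequality is sharp, and it contains both the Friedman--Mineyev theorem and Jaikin-Zapirain's theorem that compressed subgroups are inert. We also prove that $\la_1(H)$ is the best constant in the Hanna Neumann inequality for the given subgroup $H$, for ordinary as well as generalized intersections. In particular, the degree of inertia of $H$ is rational and computable.
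\end{abstract}

\maketitle

\section{Introduction}

The Hanna Neumann inequality bounds the rank of the intersection of two subgroups of a free group in terms of their ranks, regardless of how they sit in the ambient group. In this article we find the form that the inequality takes when their position is taken into account.

Let $F$ be a free group of finite rank. For a subgroup $H$ of $F$, let $\rr(H)$ be its rank and $\barr(H):=\max(\rr(H)-1,0)$ its reduced rank. For finitely generated $H,K$, let $S(H,K)$ represent the double cosets $HgK$ with $H\cap gKg^{-1}\ne\{1\}$, and put
$$
\barr(H,K):=\sum_{s\in S(H,K)}\barr(H\cap sKs^{-1}).
$$
Friedman \cite{Fr} and Mineyev \cite{Mi} proved Walter Neumann's \cite{WN} strengthened form of the Hanna Neumann conjecture,
\begin{equation}\label{FM}
\barr(H,K)\le\barr(H)\,\barr(K).
\end{equation}

It is natural to try to improve \eqref{FM} by means of the join. Imrich and M\"uller \cite{IM} showed that $\barr(H\cap K)\,\barr(\langle H,K\rangle)\le\barr(H)\,\barr(K)$ when $H$ or $K$ has finite index in $\langle H,K\rangle$. Without this hypothesis the inequality can fail by an arbitrarily large factor \cite{Hu}. Ivanov showed that the generalized join $\langle H,K,S(H,K)\rangle$ can have arbitrarily large rank even when \eqref{FM} is an equality \cite{Iv2}. He also showed that, if $H$ and $K$ have infinite index in it, the generalized join can be mapped onto a free group of rank 2 without changing $H$, $K$ or their intersections \cite{Iv1}. We will replace the rank of the join by a sequence of numbers attached to each subgroup separately.

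A {\em family} is a finite, possibly empty, list $\LL$ of finitely generated subgroups of $F$. Put $\barr(\LL):=\sum_{L\in\LL}\barr(L)$ and $\barr(H,\LL):=\sum_{L\in\LL}\barr(H,L)$. We call $\LL$ {\em inert} if $\barr(K,\LL)\le\barr(K)$ for every finitely generated $K$. For example, the factors of a free decomposition of $F$ form an inert family. A single subgroup forming an inert family is usually called {\em strongly inert}.

Let $p_H$ be the least concave nondecreasing function on $[0,\infty)$ such that
$$
p_H(\barr(\LL))\ge\barr(H,\LL)\quad\text{for every inert family }\LL ,
$$
and define
$$
\la_i(H):=p_H(i)-p_H(i-1)\quad(i\ge1),\qquad m(H):=\min\{\barr(L)\mid H\le L\le F\}.
$$

\begin{theorem}\label{Th1}
Suppose that $H,K$ are finitely generated subgroups of $F$. Then
\begin{equation}\label{main}
\barr(H,K)\le\sum_{i\ge1}\la_i(H)\,\la_i(K).
\end{equation}
The numbers $\la_i(H)$ are rational and nonincreasing, $\la_i(H)\ge1$ for $i\le m(H)$, $\la_i(H)=0$ for $i>m(H)$, and $\sum_i\la_i(H)=\barr(H)$.
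\end{theorem}

One may think of $H$ as a positive operator with eigenvalues $\la_i(H)$ and trace $\barr(H)$. Then \eqref{FM} corresponds to $\operatorname{tr}AB\le\operatorname{tr}A\operatorname{tr}B$, while \eqref{main} corresponds to von Neumann's trace inequality.

Three known theorems are special cases, and none of them is used in the proof. Clearly \eqref{main} implies \eqref{FM}. If $H$ has index $j$ in $F$, then $\la_i(H)=j$ for $i\le\barr(F)$, and we recover the inequality of Imrich and M\"uller. If $H$ is {\em compressed}, that is, $m(H)=\barr(H)$, then all nonzero $\la_i(H)$ equal 1, so $\barr(H,K)\le\barr(K)$. This is Jaikin-Zapirain's solution \cite{JZ2} of a conjecture of Dicks and Ventura \cite{DiV}.

Our second result gives the best constant for every subgroup.

\begin{theorem}\label{Th2}
Suppose that $H$ is a finitely generated noncyclic subgroup of $F$, and let $K$ range over all such subgroups. Then
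$$
\la_1(H)=\max_K\frac{\barr(H,K)}{\barr(K)}=\sup_K\frac{\barr(H\cap K)}{\barr(K)} .
$$
The maximum is attained at a strongly inert subgroup of reduced rank at most $m(H)$. In particular, $\la_1(H)$ is a fraction with numerator at most $\barr(H)$ and denominator at most $m(H)$. The supremum need not be attained.
\end{theorem}

The maximum, divided by $\barr(H)$, is the Walter Neumann coefficient of $H$. Ivanov \cite{Iv3} proved by linear programming that it is rational, computable in exponential time, and attained at a subgroup of at most doubly exponential size. Theorem~\ref{Th2} shows that it takes only finitely many values on subgroups of a given rank.

The supremum is the {\em degree of inertia} of Roy and Ventura \cite{RV}. Whether it is computable, and whether it is always attained, are recorded as open questions in \cite{DeV}. By Theorem~\ref{Th2} and Ivanov's algorithm, the answers are yes and no, respectively.

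The following consequence of Theorem~\ref{Th1} involves ranks only.

\begin{corollary}\label{Cor}
Suppose that $H,K$ are finitely generated noncyclic subgroups of $F$, and let $m=m(H)$, $n=m(K)$. Then
$$
\barr(H,K)\le(\barr(H)-m+1)(\barr(K)-n+1)+\min(m,n)-1 .
$$
In particular, if \eqref{FM} is an equality, then each of $H,K$ lies in a subgroup of rank~$2$.
\end{corollary}

These bounds are sharp. For any two finite nonincreasing sequences of positive integers, we will construct subgroups $H,K$ which have these sequences as their nonzero numbers $\la_i$ and satisfy $\barr(H\cap K)=\sum_i\la_i(H)\la_i(K)$. Hence the bound of Corollary~\ref{Cor} is attained for all admissible values of its four parameters.

The theorems are deduced from Theorem~\ref{str}. It says that, in all its intersections, $H$ is dominated by a positive combination of inert families having the same total reduced rank as $H$.

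Several ideas in the proof come from earlier work. Expressing reduced ranks as $L^2$-Betti numbers, and using an order on $F$, goes back to Mineyev \cite{Mi}. The passage to modules and division rings follows Jaikin-Zapirain \cite{JZ1}, \cite{JZ2} and Antol\'in and Jaikin-Zapirain \cite{AJ}. Combining supermodularity with the symmetries of a finite covering is Friedman's idea \cite{Fr}, and $p_H$ is a polygon of Harder--Narasimhan type \cite{HN}.

The closest result is the $L^2$-subgroup rigidity theorem of \cite{JZ2}, which corresponds to the last vertex of this polygon. Our main step is to show that every vertex comes from subgroups. A related theorem of Jaikin-Zapirain, on the stability of the compressed rank $m(H)+1$, appears in an appendix to \cite{Sh}, where a variant of the Imrich--M\"uller inequality is derived from it.

\section{Preliminaries}

Let $a_1,\dots,a_r$ be a basis of $F$, $r\ge2$. Let $\kk$ be the algebraic closure of a finite field and $R:=\kk[F]$. A {\em module} is a left $R$-module. Unadorned tensor products are over $\kk$, and $F$ acts diagonally on a tensor product of modules.

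Every submodule of a free $R$-module is free \cite{Le}. Also, $F$ acts on every finite-dimensional module through a finite quotient, because the matrices of the $a_i$ have entries in a finite field.

Fix a two-sided invariant total order on $F$. If $S,S'\subseteq F$ are well ordered, then so is $SS'$, and each element of $F$ has only finitely many factorizations $gh$ with $g\in S$, $h\in S'$. The formal series $\sum d_gg$, $d_g\in\kk$, with well-ordered support form a division ring $\kk((F))$. For these facts see \cite{BN}.

For $L\le F$, let $D_L$ be the division subring of $\kk((F))$ generated by $\kk[L]$, and put $D:=D_F$. A {\em $D_L$-space} is a left vector space over $D_L$. Clearly $gD_Lg^{-1}=D_{gLg^{-1}}$. We need three further properties.
\begin{enumerate}
\item[(D1)] The right $R$-submodule $D_LR$ of $D$ is isomorphic to $D_L\otimes_{\kk[L]}R$.
\item[(D2)] If $L'$ has finite index in $L$, then $D_{L'}\kk[L]=D_L$, and this $D_{L'}$-space has dimension $[L:L']$.
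\item[(D3)] $D_L\otimes_{\kk[L]}U=U$ for every $D_L$-space $U$.
\end{enumerate}
Property (D1) holds because the elements of $D_L$ are supported in $L$. For the equality in (D2) we may assume that $L'$ is normal in $L$. Then $D_{L'}\kk[L]$ is a domain of finite dimension over $D_{L'}$, hence a division ring. For (D3), note that the elements $d$ with $d\otimes1=1\otimes d$ in $D_L\otimes_{\kk[L]}D_L$ form a division subring containing $\kk[L]$.

Every module $X$ has the free resolution
\begin{equation}\label{res}
0\to(R\otimes X)^r\to R\otimes X\to X\to0 ,
\end{equation}
in which $R$ acts on the first factors, and $1\otimes x$ in the $i$th summand is sent to $a_i\otimes x-1\otimes a_ix$. Hence $Z(X):=\Tor_1^R(D,X)$ and $D\otimes_RX$ are the kernel and the cokernel of the map
$$
\partial:(D\otimes X)^r\to D\otimes X,\qquad(d_i\otimes x_i)_i\mapsto\sum_i(d_ia_i\otimes x_i-d_i\otimes a_ix_i).
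$$
For $L\le F$, put
$$
Z_L(X):=\Tor_1^{\kk[L]}(D_L,X)=\Tor_1^R(D_LR,X).
$$
This is the $D_L$-subspace of $Z(X)$ formed by the tuples with entries in $D_LR\otimes X$. Denote
$$
\beta_L(X):=\dim_{D_L}Z_L(X),\qquad\beta(X):=\beta_F(X),\qquad Z_L:=Z_L(\kk),\qquad Z:=Z(\kk).
$$
These spaces have the following properties.
\begin{enumerate}
\item[(Z1)] We have $gZ_L(X)=Z_{gLg^{-1}}(X)$. If $L'\le L$, then $Z_{L'}(X)\subseteq Z_L(X)$. This inclusion depends only on the restriction of $X$ to $L$, and by (D2) it is an equality when the index is finite.
\item[(Z2)] An exact sequence $0\to X'\to X\to X''\to0$ induces an exact sequence
$$
0\to Z(X')\to Z(X)\to Z(X'')\to D\otimes_RX'\to D\otimes_RX\to D\otimes_RX''\to0,
$$
and likewise for every subgroup $L$ in place of $F$.
\item[(Z3)] $\beta(\kk[F/L]\otimes X)=\beta_L(X)$ and $\beta_L(\kk)=\barr(L)$. For finitely generated $H,K$ we have $\beta_H(\kk[F/K])=\barr(H,K)$.
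\end{enumerate}
To see (Z3), note that $\kk[F/L]\otimes X\cong R\otimes_{\kk[L]}X$, whence $Z(\kk[F/L]\otimes X)\cong D\otimes_{D_L}Z_L(X)$. A basis of $L$ presents $Z_L$ as the kernel of a map from a $D_L$-space of dimension $\rr(L)$ to $D_L$, and this map is onto if $L\ne\{1\}$. Finally, the orbits of $F$ on $F/H\times F/K$ correspond to the double cosets $HgK$ and have stabilizers $H\cap gKg^{-1}$.

\section{Five Lemmas}

Following \cite{JZ2}, we call a module $N$ {\em torsion-free} if it embeds in a $D$-space. Equivalently, the map $N\to D\otimes_RN$ is injective.

For a module $X$, let $X((F))$ be the space of formal sums $\sum_gx_g\cdot g$, $x_g\in X$, with well-ordered support. It is a $D$-space under
$$
\Big(\sum_hd_hh\Big)\Big(\sum_gx_g\cdot g\Big):=\sum_{h,g}d_h(hx_g)\cdot hg .
$$
The map $x\otimes\sum d_gg\mapsto\sum(d_gx)\cdot g$ embeds the module $X\otimes D$ in $X((F))$. It induces a $D$-linear map
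$$
\Psi_X:D\otimes_R(X\otimes D)\to X((F)),
$$
which is natural in $X$.

\begin{lemma}\label{tf}
Suppose that $N$ is a torsion-free module and $X$ is any module. Then $Z(N)=0$ and $X\otimes N$ is torsion-free. In addition, $\Psi_X$ is injective if $X$ is free.
\end{lemma}

\begin{proof}
A $D$-space is a direct sum of copies of $D$, so for the first two claims we may take $N=D$. The module $X\otimes D$ embeds in the $D$-space $X((F))$, hence is torsion-free.

Regard $D\otimes D$ as a space of functions on $F\times F$. Let $z=(z_1,\dots,z_r)\in Z(D)$ and $\gamma\in F$. Give the edge from $g$ to $ga_i$ in the Cayley tree of $F$ the weight $z_i(g,h)$, where $ga_ih=\gamma$. Since supports are well ordered, only finitely many weights are nonzero. The boundary of this 1-chain at a vertex $g$ is the value of $\partial z$ at $(g,g^{-1}\gamma)$, which is $0$. A tree has no nonzero finite cycles, and $\gamma$ is arbitrary, so $z=0$.

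For the last claim we may take $X=R$. The module $R\otimes D$ is free on a $\kk$-basis of $1\otimes D$, so $D\otimes_R(R\otimes D)=D\otimes D$. The coefficient of $\Psi_R(d\otimes d')$ at $hg$ is an element of $R$, and its coefficient at $h$ is $d_hd'_g$. Thus every element of $D\otimes D$ can be read off from its image.
\end{proof}

For a module $X$, let $\core X$ be the submodule generated by all elements $(\theta\otimes\id)(z_i)$, where $(z_1,\dots,z_r)\in Z(X)$ and $\theta:D\to\kk$ is $\kk$-linear.

\begin{lemma}\label{core}
Let $X$ be a module and $M=\core X$.
\begin{enumerate}
\item[(a)] $M$ is the smallest submodule of $X$ with $Z(M)=Z(X)$. Moreover, $Z_L(M)=Z_L(X)$ for all $L\le F$.
\item[(b)] A homomorphism $X\to X'$ maps $M$ into $\core X'$. It maps $M$ onto $\core X'$ if $Z(X)\to Z(X')$ is onto.
\item[(c)] If $Z(N)=0$, then every homomorphism $M\to N$ is zero. Also, $D\otimes_RM=0$.
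\item[(d)] If $\beta(X)$ is finite, then $M$ is finitely presented.
\end{enumerate}
\end{lemma}

\begin{proof}
An element $y\in D\otimes X$ lies in $D\otimes X_0$, where $X_0$ is a subspace of $X$, if and only if $(\theta\otimes\id)(y)\in X_0$ for all $\theta$. This gives (a). Part (b) holds because homomorphisms commute with the maps $\theta\otimes\id$.

By (a), $\core M=M$, so the first claim of (c) follows from (b). By Lemma~\ref{tf}, it applies to the natural map $M\to D\otimes_RM$, whose image spans $D\otimes_RM$. This gives the second claim.

If $\beta(X)$ is finite, the entries of a $D$-basis of $Z(X)$ lie in $D\otimes X_0$ for some finite-dimensional $X_0\subseteq M$. The same then holds for all of $Z(X)$, so $X_0$ generates $M$. Write $M=R^n/P$. The module $P$ is free, and the exact sequence $Z(M)\to D\otimes_RP\to D^n$ shows that its rank is finite.
\end{proof}

\begin{lemma}\label{model}
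For every $D$-subspace $W$ of $Z$, there is an exact sequence of modules
$$
0\to U\to E\overset{\ep}{\to}\kk\to0,
$$
where $U$ is a finite-dimensional $D$-space, such that $\ep$ maps $Z_L(E)$ isomorphically onto $W\cap Z_L$ for every $L\le F$. For every module $X$ and every submodule $E'$ of $E$, the map $Z(X\otimes E')\to Z(X)$ induced by $\id\otimes\ep$ is injective.
\end{lemma}

\begin{proof}
Put $U:=Z/W$. Recall that $Z$ is the subspace of $D^r$ defined by $\sum d_i(a_i-1)=0$. Extend the quotient map $Z\to U$ to a $D$-linear map $D^r\to U$, and let $u_1,\dots,u_r$ be the images of the standard basis vectors. Let $E:=U\oplus\kk e$, with $a_ie:=e+u_i$ and $\ep(e):=1$.

The connecting map $Z\to D\otimes_RU=U$ of (Z2) sends $(d_i)_i$ to $-\sum d_iu_i$, so its kernel is $W$. By (D3), the connecting map for $L$ is the restriction of this map to $Z_L$. Since $Z_L(U)\subseteq Z(U)=0$, the first claim follows. For the second, the kernel of $X\otimes E'\to X$ lies in $X\otimes U$, so Lemma~\ref{tf} and (Z2) apply.
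\end{proof}

We call $E$ a {\em model} of $W$, and we regard $Z(X\otimes E)$ as a subspace of $Z(X)$. The next lemma shows that this subspace can be detected in a finite-dimensional quotient of $X$. Its proof begins with a linear version of M.~Hall's theorem, cf.\ \cite{Le}.

\begin{lemma}\label{fd}
Suppose that $X$ is a finitely presented module and $E_1,\dots,E_\ell$ are models of subspaces of $Z$. Then $X$ has a finite-dimensional quotient $V$ such that $Z(X)\to Z(V)$ is injective and, inside $Z(V)$,
$$
Z(X)\cap Z(V\otimes E_j)=Z(X\otimes E_j),\qquad j=1,\dots,\ell .
$$
\end{lemma}

\begin{proof}
Take a finite presentation of $X$ with generators $x_1,\dots,x_n$. Let $S\subseteq F$ be a finite set that contains $1$ and the supports of all coefficients of the relations, and is closed under taking suffixes of reduced words. Let $X_0$ be the span of the elements $gx_t$ with $g\in S$, and put $X_i:=X_0\cap a_i^{-1}X_0$ for $i=1,\dots,r$.

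Consider the quotient of the free module $R\otimes X_0$ by the relations $a_i\otimes x=1\otimes a_ix$, $x\in X_i$. In it $g\otimes x_t=1\otimes gx_t$ for $g\in S$, by induction on the length of $g$. So this quotient is generated by the elements $1\otimes x_t$, which satisfy the defining relations of $X$. Hence it is isomorphic to $X$.

Extend each map $a_i:X_i\to X_0$ to a linear automorphism of $X_0$. This makes $X_0$ a module $V_0$, which is a quotient of $X$. Comparing the above presentation of $X$ with the resolution \eqref{res} of $V_0$, we see that the kernel $C_0$ of $X\to V_0$ is isomorphic to $\bigoplus_iR\otimes(X_0/X_i)$. Thus $C_0$ is free.

Let $C$ range over the submodules of finite codimension in $C_0$. Their intersection is $0$, because $F$ is residually finite. Each $C$ is free, so $Z(X)$ embeds in $Z(X/C)$. In particular, $\beta(X)$ is finite.

Fix a model $E$, with kernel $U\cong D^d$. Let $\delta:Z(X)\to D\otimes_R(X\otimes U)$ be the connecting map, whose kernel is $Z(X\otimes E)$. Put
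$$
Y_C:=Z(X)\cap Z((X/C)\otimes E).
$$
By naturality and (Z2), $z\in Y_C$ if and only if $\delta(z)$ comes from $D\otimes_R(C\otimes U)$.

Suppose that $z$ lies in every $Y_C$, and let $\delta(z)$ come from $\xi\in D\otimes_R(C_0\otimes U)$. Apply the maps $\Psi$ to each of the $d$ coordinates. All coefficients of $\Psi_{C_0}(\xi)=\Psi_X(\delta(z))$ lie in every $C$, so they vanish. By Lemma~\ref{tf}, $\xi=0$, and so $\delta(z)=0$. Hence $\bigcap_CY_C=Z(X\otimes E)$.

The spaces $Y_C$ decrease with $C$ and have finite dimension. Therefore $Y_C=Z(X\otimes E)$ for all sufficiently small $C$. Choose $C$ that works for each of $E_1,\dots,E_\ell$, and put $V:=X/C$.
\end{proof}

The last lemma of this section is the one that produces subgroups.

\begin{lemma}\label{perm}
Suppose that $E$ is a model of a subspace of $Z$, that $M=\core E$, and that $\beta(M\otimes E)=\beta(E)$. Then $M$ has a $\kk$-basis $\Omega$ which is permuted by $F$, and $\ep(\omega)=1$ for all $\omega\in\Omega$.
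\end{lemma}

\begin{proof}
We have $Z(M\otimes E)\subseteq Z(E\otimes E)$, and $\pi:=\id\otimes\ep$ embeds $Z(E\otimes E)$ in $Z(E)$. By the hypothesis, both embeddings are bijective. By symmetry, $Z(E\otimes M)=Z(E\otimes E)$ as well. Lemma~\ref{core}(a) now gives
$$
P:=\core(E\otimes E)\subseteq(M\otimes E)\cap(E\otimes M)=M\otimes M .
$$

By Lemma~\ref{core}(b), $\pi$ maps $P$ onto $M$. The kernel $Q$ of $P\to M$ lies in $E\otimes U$, so it is torsion-free. In the exact sequence
$$
Z(P)\to Z(M)\to D\otimes_RQ\to D\otimes_RP
$$
the first map is onto and the last term is $0$. Hence $D\otimes_RQ=0$, and so $Q=0$. Let $\Delta:M\to M\otimes M$ be the inverse of $P\to M$. It is a homomorphism of modules with $(\id\otimes\ep)\Delta=\id$.

By Lemma~\ref{model}, $\ep^{\otimes n}$ embeds $Z(M^{\otimes n})$ in $Z$. Thus $Z(\ker\ep^{\otimes n})=0$, and Lemma~\ref{core}(c) yields the following.
\begin{enumerate}
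\item[$(*)$] Two homomorphisms $M\to M^{\otimes n}$ are equal if their compositions with $\ep^{\otimes n}$ are equal.
\end{enumerate}
For $n=1,2,3$, this shows that $\Delta$ has counit $\ep$, is cocommutative, and is coassociative. So $M$ is a cocommutative coalgebra on which $F$ acts by automorphisms.

A cocommutative coalgebra over an algebraically closed field is the direct sum of its irreducible components. Each component contains exactly one group-like element, that is, an element $\omega$ with $\Delta\omega=\omega\otimes\omega$ and $\ep(\omega)=1$; see \cite[\S8.0]{Sw}. Write $M=\bigoplus_{\omega\in\Omega}M_\omega$ accordingly. The group $F$ permutes $\Omega$, and $gM_\omega=M_{g\omega}$.

Define $\rho:M\to M$ by $\rho(x):=\ep(x)\omega$ for $x\in M_\omega$. This is a homomorphism of modules with $\ep\rho=\ep$. By $(*)$, $\rho=\id$. Hence $\Omega$ is a basis of $M$.
\end{proof}

\section{Proofs of Theorems~\ref{Th1} and~\ref{Th2}}

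Fix a finitely generated noncyclic subgroup $H$ of $F$. For a $D$-subspace $W$ of $Z$, put
$$
f(W):=\dim_{D_H}(W\cap Z_H).
$$
Let $p$ be the least concave function on $[0,r-1]$ with $p(\dim_DW)\ge f(W)$ for all $W$. It is piecewise linear, $p(0)=0$, and its maximum is $p(r-1)=\barr(H)$.

Let $0=q_0<q_1<\dots<q_\ell$ be the vertices of $p$, up to the first point $q_\ell$ at which $p$ takes the value $\barr(H)$. These are integers. Let $\mu_j$ be the slope of $p$ on $[q_{j-1},q_j]$, and put $\mu_{\ell+1}:=0$. The numbers $c_j:=\mu_j-\mu_{j+1}$, $j=1,\dots,\ell$, are positive and rational, and
\begin{equation}\label{p}
p(t)=\sum_{j=1}^\ell c_j\min(t,q_j).
\end{equation}

For $j=0,\dots,\ell$, choose a subspace $W_j$ with $\dim_DW_j=q_j$ and $f(W_j)=p(q_j)$. By concavity, $W_j$ maximizes $f(W)-\mu_{j+1}\dim_DW$. For $j\ge1$, let $E_j$ be a model of $W_j$.

\begin{lemma}\label{key}
If $X$ is a finitely presented module, then
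$$
\beta_H(X)\le\sum_{j=1}^\ell c_j\,\beta(X\otimes E_j).
$$
\end{lemma}

\begin{proof}
Let $V$ be given by Lemma~\ref{fd}. Choose a normal subgroup $G$ of finite index in $F$ that acts trivially on $V$. By (Z1), there is an identification of $D_G$-spaces
$$
Z(V)=Z_G(V)=Z_G\otimes V=Z\otimes V .
$$
Under it, $Z_L(V)=Z_L\otimes V$ for $L\le G$, and $Z(V\otimes E_j)=W_j\otimes V$. Note that this space carries two actions of $F$, which agree on $G$. One comes from the $D$-space structure of $Z(V)$, and the other is the action on the factor $Z$.

Put $H_g:=g(H\cap G)g^{-1}\le G$. For $\mu\ge0$ and a $D_G$-subspace $Y$ of $Z\otimes V$, define
$$
\Phi_\mu(Y):=\frac1{[F:G]}\Bigg(\frac1{[H:H\cap G]}\sum_{gG\in F/G}\dim_{D_{H_g}}\big(Y\cap(Z_{H_g}\otimes V)\big)-\mu\dim_{D_G}Y\Bigg).
$$
Each summand depends only on the coset $gG$, because $Y$ is $G$-invariant. If $Y$ is invariant under either action of $F$, then all summands are equal. Hence (Z1) and (D2) give
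\begin{equation}\label{Phi1}
\Phi_\mu(Y)=\dim_{D_H}(Y\cap Z_H(V))-\mu\dim_DY
\end{equation}
for every $D$-subspace $Y$ of $Z(V)$, and
\begin{equation}\label{Phi2}
\Phi_\mu(W\otimes V)=(f(W)-\mu\dim_DW)\dim_\kk V
\end{equation}
for every $D$-subspace $W$ of $Z$.

For any subspace $B$, we have $(Y\cap B)+(Y'\cap B)\subseteq(Y+Y')\cap B$. It follows that
\begin{equation}\label{super}
\Phi_\mu(Y)+\Phi_\mu(Y')\le\Phi_\mu(Y+Y')+\Phi_\mu(Y\cap Y').
\end{equation}
The function $\Phi_\mu$ takes finitely many values, and by \eqref{super} the sum of two maximizers is a maximizer. So there is a largest maximizer $Y^*$.

The group $F\times\mathrm{GL}(V)$, acting on the two factors of $Z\otimes V$, permutes the $D_G$-subspaces and preserves $\Phi_\mu$. Therefore it preserves $Y^*$. Since $\mathrm{GL}(V)$ spans $\mathrm{End}(V)$, we have $Y^*=W\otimes V$ for an $F$-invariant $D_G$-subspace $W$ of $Z$. By (D2), $W$ is a $D$-subspace.

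It now follows from \eqref{Phi2} that $W_j\otimes V$ maximizes $\Phi_{\mu_{j+1}}$. Taking $Y'=W_j\otimes V$ in \eqref{super}, we obtain, for every $Y$,
\begin{equation}\label{cut}
\Phi_{\mu_{j+1}}(Y)\le\Phi_{\mu_{j+1}}(Y\cap(W_j\otimes V)),\qquad j=0,\dots,\ell .
\end{equation}

Put $Y_{\ell+1}:=Z(X)$ and $Y_j:=Y_{j+1}\cap(W_j\otimes V)$ for $j=\ell,\dots,0$. These are $D$-subspaces of $Z(V)$, and $Y_0=0$. By the choice of $V$, $Y_j\subseteq Z(X\otimes E_j)$ for $1\le j\le\ell$. Let $y_j:=\dim_DY_j$ and $h_j:=\dim_{D_H}(Y_j\cap Z_H(V))$. By \eqref{Phi1} and \eqref{cut},
$$
h_{j+1}-h_j\le\mu_{j+1}(y_{j+1}-y_j),\qquad j=0,\dots,\ell .
$$
Since $Z_H(X)$ embeds in $Z(X)\cap Z_H(V)$, summation yields
$$
\beta_H(X)\le h_{\ell+1}\le\sum_{j=1}^\ell c_jy_j\le\sum_{j=1}^\ell c_j\,\beta(X\otimes E_j).\qedhere
$$
\end{proof}

We can now prove the structure theorem on which everything else rests.

\begin{theorem}\label{str}
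Suppose that $H$ is a finitely generated noncyclic subgroup of $F$. Then there are inert families $\LL_1,\dots,\LL_\ell$, of reduced ranks $0<q_1<\dots<q_\ell$, and positive rational numbers $c_1,\dots,c_\ell$ with the following properties.
\begin{enumerate}
\item[(a)] $\barr(H,K)\le\sum_jc_j\,\barr(K,\LL_j)$ for every finitely generated $K\le F$.
\item[(b)] $\barr(H,\LL_i)=\sum_jc_j\min(q_i,q_j)$ for $i=1,\dots,\ell$.
\item[(c)] $\sum_jc_jq_j=\barr(H)$, $c_\ell\ge1$, and $q_\ell=m(H)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $q_j$, $c_j$, $E_j$ be as above and put $M_i:=\core E_i$. By Lemmas~\ref{core} and~\ref{model}, $M_i$ is finitely presented, $\beta(M_i)=q_i$, and $\beta_H(M_i)=f(W_i)=p(q_i)$. Applying the last claim of Lemma~\ref{model} to each factor in turn, we get $\beta(M_i\otimes E_j)\le\min(q_i,q_j)$. Hence Lemma~\ref{key} and \eqref{p} give
$$
p(q_i)=\beta_H(M_i)\le\sum_jc_j\,\beta(M_i\otimes E_j)\le\sum_jc_j\min(q_i,q_j)=p(q_i).
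$$
So equality holds in every term. In particular, $\beta(M_i\otimes E_i)=q_i=\beta(E_i)$. By Lemma~\ref{perm}, $M_i=\kk[\Omega_i]$ for an $F$-set $\Omega_i$.

Since $M_i$ is finitely generated, $\Omega_i$ has finitely many orbits. Let $\LL_i$ consist of one point stabilizer from each orbit. By (Z3), the reduced ranks of these subgroups add up to $q_i$, so they are finitely generated. For every finitely generated $K$,
\begin{equation}\label{KL}
\barr(K,\LL_i)=\beta_K(M_i)=\beta_K(E_i)=\dim_{D_K}(W_i\cap Z_K)\le\barr(K).
\end{equation}
Thus $\LL_i$ is inert. Taking $K=H$ in \eqref{KL} gives (b). Part (a) is Lemma~\ref{key} for $X=\kk[F/K]$, in view of (Z3) and \eqref{KL}.

It remains to prove (c). The first equality says that $p(q_\ell)=\barr(H)$. Every $D$-subspace $W$ containing $Z_H$ has $f(W)=\barr(H)$, and hence has dimension at least $q_\ell$. For $W=W_{\ell-1}+DZ_H$ this gives
$$
q_\ell\le q_{\ell-1}+\barr(H)-f(W_{\ell-1})=q_{\ell-1}+p(q_\ell)-p(q_{\ell-1}),
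$$
that is, $c_\ell=\mu_\ell\ge1$. For $W=DZ_L$, where $H\le L$, it gives $q_\ell\le\barr(L)$. Hence $q_\ell\le m(H)$.

For the reverse inequality, it suffices to show that $H$ fixes a point of $\Omega_\ell$. Put $M:=M_\ell$, and let $N$ be the kernel of $\ep:M\to\kk$. Since $f(W_\ell)=\barr(H)$, the map $Z_H(M)\to Z_H$ is onto. By (Z2), the map $D_H\otimes_{\kk[H]}N\to D_H\otimes_{\kk[H]}M$ is then injective. As $N$ lies in a $D_H$-space, it embeds in $D_H\otimes_{\kk[H]}N$. Therefore the kernel $M'$ of $M\to D_H\otimes_{\kk[H]}M$ meets $N$ trivially.

Since $Z_H(M)\ne0$, Lemma~\ref{tf}, applied to $H$ in place of $F$, shows that $M'\ne0$. So $M'$ is spanned by an $H$-fixed vector $v$ with $\ep(v)=1$. Let $\omega\in\Omega_\ell$ lie in the support of $v$. The $H$-orbit of $\omega$ is finite, so some $h\ne1$ in $H$ fixes $v-\omega\in N$. But $h-1$ is invertible in $D$ and $N$ is torsion-free. Hence $v=\omega$, as required.
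\end{proof}

{\em Proof of Theorem~\ref{Th1}}. If $H$ is cyclic, then $p_H=0$ and all claims are clear. Let $H$ be noncyclic, apply Theorem~\ref{str}, and use \eqref{p} to define $p$ on $[0,\infty)$.

Let $\LL$ be an inert family. Since both $\LL$ and $\LL_j$ are inert,
$$
\sum_{L\in\LL}\barr(L,\LL_j)\le\min(\barr(\LL),q_j).
$$
By (a), it follows that $\barr(H,\LL)\le p(\barr(\LL))$. Equality holds for the empty family and, by (b), for each $\LL_i$. Hence $p_H=p$, and
$$
\la_i(H)=\sum_{j:\,q_j\ge i}c_j .
$$
Together with (c), this proves the claims about the numbers $\la_i(H)$. Finally, by (a) and the definition of $p_K$,
$$
\barr(H,K)\le\sum_jc_j\,p_K(q_j)=\sum_jc_j\sum_{i\le q_j}\la_i(K)=\sum_i\la_i(H)\la_i(K).\qed
$$

\smallskip

In the remaining arguments we use Stallings graphs \cite{St}. For a nontrivial finitely generated $K$, let $\Gamma_K$ be the finite connected labeled graph, with no vertices of degree less than 2, that represents the conjugacy class of $K$. For a finite graph $\Gamma$, let $\barr(\Gamma)$ be the sum of the reduced ranks of the fundamental groups of its components. The components of the pullback $\Gamma_H\times\Gamma_K$ that are not trees correspond to the subgroups $H\cap sKs^{-1}$, $s\in S(H,K)$, see \cite{WN}. So $\barr(\Gamma_H\times\Gamma_K)=\barr(H,K)$.

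Call an edge {\em essential} if it lies on a cyclically reduced closed path in a component with noncyclic fundamental group. Deleting an edge lowers $\barr$ by 1 if the edge is essential, and otherwise leaves $\barr$ unchanged. Immersions take essential edges to essential edges. Hence, if $\Gamma'\to\Gamma$ is an immersion and the set $\tilde e$ of preimages of an edge $e$ has $d$ elements, then
\begin{equation}\label{del}
\barr(\Gamma')-\barr(\Gamma'\setminus\tilde e)\le d\,\big(\barr(\Gamma)-\barr(\Gamma\setminus e)\big).
\end{equation}

\smallskip

{\em Proof of Theorem~\ref{Th2}}. By Theorem~\ref{Th1}, $\barr(H\cap K)\le\barr(H,K)\le\la_1(H)\barr(K)$. By Theorem~\ref{str}(b), $\barr(H,\LL_1)=\la_1(H)\barr(\LL_1)$. So some noncyclic member $L$ of $\LL_1$ satisfies $\barr(H,L)=\la_1(H)\barr(L)$. This subgroup is strongly inert, $\barr(L)\le q_1\le m(H)$, and $\barr(H,L)\le\barr(H)$. This proves the claims about the maximum.

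We turn to the supremum. Let $B_1,\dots,B_n$ be the components of $\Gamma_H\times\Gamma_L$ with positive reduced rank, and let $B_i$ correspond to $H\cap g_iLg_i^{-1}$. If $n=1$, we may take $K=g_1Lg_1^{-1}$. Suppose that $n\ge2$. We will pass to a covering of $\Gamma_L$ and connect the resulting components by relatively few new arcs.

No $B_i$ is a covering of $\Gamma_H$. Otherwise $H\cap g_iLg_i^{-1}$ would have finite index in $H$, so $g_iLg_i^{-1}\cap g_jLg_j^{-1}$ would be noncyclic for $j\ne i$. This would give $\barr(L,L)>\barr(L)$, contrary to the strong inertness of $L$. Hence there are a vertex $(x_i,y_i)$ of $B_i$ and an oriented edge $e_i$ of $\Gamma_H$ starting at $x_i$, such that no edge starting at $y_i$ has the same label as $e_i$.

Fix $T\ge2n$. By residual finiteness, there is a connected regular covering $\Gamma'\to\Gamma_L$, of finite degree $d$, such that the image of each $\pi_1(B_i)$ in the deck group has order at least $T$. Let $B'_1,\dots,B'_t$ be the components of $\Gamma_H\times\Gamma'$ lying over $B_1,\dots,B_n$. Then
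$$
t\le nd/T,\qquad\sum_k\barr(B'_k)=d\,\barr(H,L).
$$

If $B'_k$ lies over $B_i$, call a vertex $y$ of $\Gamma'$ {\em admissible for $k$} if $y$ lies over $y_i$ and $(x_i,y)\in B'_k$. Each $k$ has at least $T\ge2n$ admissible vertices, and each vertex is admissible for at most $n$ indices. By Hall's marriage theorem, we can choose vertices $u_k,v_k$ admissible for $k$ so that all $2t$ of them are distinct.

Let $k<t$, and let $B'_k$, $B'_{k+1}$ lie over $B_i$, $B_j$, respectively. The graph $\Gamma_H$ is connected, is not a circle, and has no vertices of degree less than 2. So it contains a reduced path that begins with $e_i$ and ends with $e_j^{-1}$. Attach to $\Gamma'$ a new arc from $v_k$ to $u_{k+1}$ with the label of this path.

Doing this for all $k<t$, we obtain a graph $\Gamma''$. By the choice of the edges $e_i$, no foldings occur in it, and $\barr(\Gamma'')=d\,\barr(L)+t-1$. The new arcs join $B'_1,\dots,B'_t$ into one component of $\Gamma_H\times\Gamma''$. Therefore, for a suitable conjugate $K$ of $\pi_1(\Gamma'')$,
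$$
\frac{\barr(H\cap K)}{\barr(K)}\ge\frac{d\,\barr(H,L)}{d\,\barr(L)+t-1}\ge\frac{\barr(H,L)}{\barr(L)+n/T}.
$$
The right side tends to $\la_1(H)$ as $T\to\infty$.

Finally, let $F$ have basis $a,b,c$, and let $H=\langle a,b,cac^{-1},cbc^{-1}\rangle$. The graph $\Gamma_H$ consists of two vertices, each carrying loops labeled $a$ and $b$, joined by an edge labeled $c$. Since $\barr(H,\langle a,b\rangle)=2$, the supremum for $H$ is at least 2.

For a noncyclic $K$, let $\Gamma^0$ be obtained from $\Gamma_K$ by deleting the edges labeled $c$. Each of these edges has one preimage in $\Gamma_H\times\Gamma_K$, and the preimage of $\Gamma^0$ consists of two copies of $\Gamma^0$. By \eqref{del},
$$
\barr(H,K)\le2\,\barr(\Gamma^0)+\big(\barr(K)-\barr(\Gamma^0)\big).
$$
If $\Gamma_K$ has an edge labeled $c$, then $\barr(\Gamma^0)<\barr(K)$, and so $\barr(H\cap K)<2\,\barr(K)$. If it has none, then both components of the pullback are copies of $\Gamma_K$, and so $\barr(H\cap K)\le\barr(K)$. Thus the supremum equals 2 and is not attained. \qed

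\smallskip

{\em Proof of Corollary~\ref{Cor}}. Put $A:=\barr(H)-m$ and $B:=\barr(K)-n$. By Theorem~\ref{Th1}, the numbers $\la_i(H)-1$, $i\le m$, are nonnegative and add up to $A$, and similarly for $K$. Hence
$$
\sum_i\la_i(H)\la_i(K)\le\min(m,n)+A+B+AB ,
$$
which is the stated bound. It is smaller than $\barr(H)\barr(K)=(A+m)(B+n)$ by at least $mn-\min(m,n)$. This number is positive unless $m=n=1$. \qed

\smallskip

{\em Sharpness}. Let $x_1\ge x_2\ge\dots$ and $y_1\ge y_2\ge\dots$ be nonzero sequences of nonnegative integers that vanish after the $n$th term, and let $F$ have basis $a_0,\dots,a_n$. Let $\Gamma_H$ be a cycle of $x_1$ edges labeled $a_0$ with, for each $i\ge1$, loops labeled $a_i$ at $x_i$ of its vertices. Define $\Gamma_K$ in the same way from the numbers $y_i$, but with $a_0$ and $a_1$ interchanged.

The pullback $\Gamma_H\times\Gamma_K$ is connected. It has $x_1y_1$ vertices, $x_1y_1$ edges labeled $a_0$, and $x_iy_i$ edges labeled $a_i$ for $i\ge1$. Hence $\barr(H\cap K)=\sum_ix_iy_i$.

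It remains to check that $\la_i(H)=x_i$; the case of $K$ is the same. Put $L_i:=\langle a_0,\dots,a_i\rangle$. For a nontrivial finitely generated $J$, the number $\barr(J,L_i)$ is the reduced rank of the subgraph of $\Gamma_J$ with labels $a_0,\dots,a_i$. In particular, $L_i$ is strongly inert. Deleting the edges of $\Gamma_J$ labeled $a_n,\dots,a_1$, in this order, and using \eqref{del}, we get
$$
\barr(H,J)\le\sum_{i=1}^nx_i\big(\barr(J,L_i)-\barr(J,L_{i-1})\big)=\sum_{i=1}^n(x_i-x_{i+1})\,\barr(J,L_i).
$$
So an inert family $\LL$ of reduced rank $q$ satisfies
$$
\barr(H,\LL)\le\sum_{i=1}^n(x_i-x_{i+1})\min(i,q)=x_1+\dots+x_q ,
$$
and equality holds when $\LL$ consists of $L_q$, $q\le n$. Therefore $p_H(q)=x_1+\dots+x_q$, as claimed. Sequences of the form $(x_1,1,\dots,1,0,\dots)$ give equality in Corollary~\ref{Cor}.

\end{document}
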